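\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Q}{\mathbf Q}
\newcommand{\N}{\mathcal N}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\Cl}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\Ev}{\mathcal E}
\newcommand{\Bx}{\mathsf B}
\newcommand{\pc}{p_{\mathrm c}}
\newcommand{\Hyp}{\mathrm{Hyp}}
\DeclareMathOperator{\Var}{Var}

\title{Non-mean-field behavior of finite-range oriented percolation\\ below $4+1$ dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
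\noindent
We consider oriented bond percolation on $\Z^d\times\Z_+$ with a finite symmetric set of neighbors, which includes the nearest-neighbor models on the simple cubic and body-centered cubic (BCC) lattices. For every $d\le3$, we prove that the susceptibility and the critical magnetization exceed their mean-field lower bounds by a power. In particular, $\gamma>1$ and $\delta>2$ in $3+1$ dimensions. The proof uses neither planarity nor a small parameter. Its main ingredient is a Harnack inequality for critical clusters, obtained by a bootstrap argument over time scales. We deduce from it that a cluster with nearly mean-field mass spreads nearly diffusively, which is impossible for $d\le3$.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

Oriented percolation goes back to Broadbent and Hammersley~\cite{BH}. Obukhov~\cite{Ob} predicted that its upper critical dimension is $4+1$. This prediction has two halves: the critical exponents should take their mean-field values for $d>4$, and should differ from them for $d<4$.

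The first half is approached by the lace expansion. Nguyen and Yang~\cite{NY} verified the triangle condition for spread-out models in $d>4$ and for the nearest-neighbor model in high dimensions. Chen, Handa and Kamijima~\cite{CHK} reached $d\ge9$ on the BCC lattice. The triangle condition gives $\beta=\gamma=1$ and $\delta=2$~\cite{AN,BA}.

For the second half, numerical work suggests $\gamma\approx1.6$ in $d=2$ and $\gamma\approx1.25$ in $d=3$ (see the table in \cite{Sa2}). The closest rigorous result is Sakai's hyperscaling inequality $d\nu\ge\eta+2\rho$~\cite{Sa1}, where $\nu$, $\eta$ and $\rho$ are the exponents of the radius, the mean population and the survival probability. It excludes the mean-field triple $(\nu,\eta,\rho)=(1/2,0,1)$ for $d<4$. However, it allows $(2/d,0,1)$, so it does not separate $\gamma$ or $\delta$ from their mean-field values. More is known for the nearest-neighbor model in $d=1$, by planarity~\cite{DTT,Sa2}, and for long-range unoriented percolation~\cite{Hu2}. We are not aware of a published proof that $\gamma\ne1$ or $\delta\ne2$ for a finite-range oriented model in $d=2$ or $3$.

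In this paper, we prove $\gamma>1$ and $\delta>2$ in all dimensions $d\le3$.

\subsection{Model}

Fix a finite set $\N=-\N\subset\Z^d$ with $|\N|\ge2$. The choice $\N=\{-1,1\}^d$ gives the BCC lattice, and $\N=\{x:\|x\|_1=1\}$ gives the simple cubic lattice. Each bond $((x,t),(x+y,t+1))$ with $y\in\N$ is open with probability $p/|\N|$, independently of the others. Let $\mathsf C$ be the set of vertices reached from $(o,0)$ by open oriented paths. The susceptibility, the magnetization and the critical point are
\[
\chi_p=\E_p|\mathsf C|,\qquad M_{p,\lambda}=\E_p\bigl[1-e^{-\lambda|\mathsf C|}\bigr],\qquad \pc=\sup\{p:\chi_p<\infty\}.
\]
The graph contains an oriented square lattice, so $\varrho:=\pc/|\N|\in(0,1)$. The exponents are defined by $\chi_p=(\pc-p)^{-\gamma+o(1)}$ as $p\uparrow\pc$ and $M_{\pc,\lambda}=\lambda^{1/\delta+o(1)}$ as $\lambda\downarrow0$.

Unless stated otherwise, $p=\pc$. For finite $A\subset\Z^d$, let $\xi^A_t$ be the set of $x$ such that $(x,t)$ is reached from $A\times\{0\}$. Let $\G_t$ be the information up to time $t$, and set
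\[
\theta_t(A)=\Pp(\xi_t^A\ne\varnothing),\qquad \tau_t(A)=\E|\xi_t^A|.
\]
We omit $A$ when $A=\{o\}$. We have $\tau_t\ge1$ for all $t$, since otherwise submultiplicativity and continuity would make $\chi_p$ finite for some $p>\pc$. Following open bonds backward in time gives a process with the same law, which we call duality. We use the Harris and BK inequalities~\cite{Gr} and the Efron--Stein inequality~\cite{BLM}.

\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $d\le3$. There are $\varepsilon,c>0$, depending on $\N$, such that
\[
M_{\pc,\lambda}\ge c\,\lambda^{1/(2+\varepsilon)}\quad(0<\lambda\le1),\qquad
\chi_p\ge c\,(\pc-p)^{-1-\varepsilon/(2+\varepsilon)}\quad(0\le p<\pc).
\]
\end{theorem}

\begin{corollary}
For $d\le3$, we have $\gamma>1$ and $\delta>2$ whenever these exponents exist. The mean-field laws for $\chi_p$ and $M_{\pc,\lambda}$ do not hold even up to subpolynomial corrections.
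\end{corollary}

\subsection{Remark}

\begin{enumerate}
\item The theorem does not assume that any exponent exists. We do not compute $\varepsilon$, we do not prove $\beta<1$, and we say nothing about $d=4$. The restriction $d\le3$ is essential only in the last paragraph of Section~\ref{sec:complete}.
\item Several ingredients are classical. The harmonic function below is constructed as in Swart~\cite{Sw}, and the spine is a version of size-biasing~\cite{LPP}. Restarting from a living cluster is in the spirit of Menshikov~\cite{Me}. The idea of improving an assumed bound is familiar from the lace expansion~\cite{Sl}. The bound on the two-point function in Section~\ref{sec:complete} is Sakai's~\cite{Sa1}. The passage from $M_{\pc,\lambda}$ to $\chi_p$ is Newman's inequality~\cite{Ne} in its entropic form~\cite{DM,Hu1}.
\end{enumerate}

\subsection{Proof of the main result}\label{sec:proofmain}

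A \emph{scale} is a power of two, at least $1$. A \emph{capacity} is an increasing submodular function $f$ on the finite subsets of $\Z^d$ with $f(\varnothing)=0$. We write $f(o)=f(\{o\})$ and $Pf(A)=\E f(\xi^A_1)$, which is again a capacity. Let $\F_T$ be the set of translation-invariant capacities with $Pf\le e^{1/T}f$. It is preserved by $P$, and $\F_T\subset\F_r$ for $r\le T$. Every $\theta_r(\cdot)$ belongs to every $\F_T$. Another example is
\[
V_T(A)=\sum_{j\ge0}e^{-j/T}\tau_j(A)\in\F_T,\qquad G(T):=V_T(o)\ge T.
\]
Since $PV_T=e^{1/T}(V_T-|\cdot|)$, a subsequential limit of $V_T/G(T)$ is a capacity $h$ with
\[
Ph=h,\qquad h(o)=1,\qquad h(A)\le|A|,\qquad h(A+x)=h(-A)=h(A).
\]

For a set $O$ of space-time vertices, called an \emph{obstacle}, let $\xi^{A,O}$ be the process whose paths avoid $O$ after the initial time. Let $a(T)$ be the least $a\ge1$ such that
\begin{equation}\label{eq:var}
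\Var g(\xi_t^{A,O})\le a\,f(o)\,\E g(\xi_t^{A,O})
\end{equation}
for all $f\in\F_T$, all capacities $g\le f$, all $t\le T$ and all $A,O$. The vertices of $\xi_1^{A,O}$ are present independently, and submodularity gives $\sum_{x\in S}(g(S)-g(S\setminus x))\le g(S)$. Hence $a(1)=1$ by the Efron--Stein inequality. The conditional expectation of $g(\xi_t^{A,O})$ at time $u$ is $g_u(\xi_u^{A,O})$, for a capacity $g_u\le ef$. Adding variances over blocks of length $r$ gives $a(T)\le e(T/r)a(r)$ for scales $r\le T$. Define
\[
\alpha(T)=eT\min_{r\le T}a(r)/r,
\]
the minimum being over scales. Then $a(T)\le\alpha(T)\le e\,a(T)$, $e\le\alpha(T)\le eT$, and $\alpha(T)/T$ is non-increasing. In particular, \eqref{eq:var} holds with $a=\alpha(T)$. Mean-field behavior corresponds to $\alpha(T)\asymp G(T)\asymp T$.

\begin{proposition}\label{prp:dich}
Let $d\le3$. There is $\varepsilon\in(0,1)$ such that every large scale $n$ satisfies $\alpha(n)\le n^{1-\varepsilon}$ or $G(n)\ge n^{1+\varepsilon}$.
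\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For small $\lambda$, let $n$ be the least scale with $n^{2+\varepsilon}\lambda\ge1$. For $0\le Y\le|\mathsf C|$ and $\lambda'\le\lambda$, we have $M_{\pc,\lambda}\ge\lambda'\E Y-\lambda'^2\E Y^2/2$.

If $G(n)\ge n^{1+\varepsilon}$, take $Y=\sum_ue^{-u/n}|\xi_u|$, so that $\E Y=G(n)$. By Efron--Stein, the $u$-th increment of its Doob martingale has variance at most $e^{-2u/n}G(n)P^uV_n(o)\le e^{-u/n}G(n)^2$. Thus $\E Y^2\le2nG(n)^2$, and we take $\lambda'=1/(2nG(n))$.

If $\alpha(n)\le n^{1-\varepsilon}$, let $T$ be the least scale at least $n^{1+\varepsilon}$, so that $\alpha(T)\le2n$. Take $Y=\sum_{u<T}h(\xi_u)$. Then $\E Y=T$ and $\E Y^2\le3nT^2$, and we take $\lambda'=1/(3nT)$.

In both cases $M_{\pc,\lambda}\ge1/(6n)$, which is the first claim. Next, for $p<\pc$, reveal the $|\N||\mathsf C|$ bonds leaving $\mathsf C$. The relative entropy of this exploration under $\Pp_p$, with respect to $\Pp_{\pc}$, is at most $C(\pc-p)^2\chi_p$. Jensen's inequality gives
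\[
1-M_{\pc,\lambda}\ge\exp\bigl(-\lambda\chi_p-C(\pc-p)^2\chi_p\bigr).
\]
The choice $\lambda=(\pc-p)^2$ proves the second claim.
\end{proof}

The rest of the paper proves Proposition~\ref{prp:dich}, in the following steps.
\begin{enumerate}
\item Derive bounds on capacities from a bootstrap hypothesis (Section~\ref{sec:cap}).
\item Improve the hypothesis. This gives a Harnack inequality at the scales where $\alpha$ is nearly linear (Section~\ref{sec:improve}).
\item Bound the displacement of all open paths (Section~\ref{sec:disp}).
\item Show that a distinguished path has nearly uncorrelated increments (Section~\ref{sec:spine}).
\item Obtain a contradiction for $d\le3$ (Section~\ref{sec:complete}).
\end{enumerate}

\section{Bounds on capacities}\label{sec:cap}

\subsection{The bootstrap hypothesis}

The Cauchy--Schwarz inequality and \eqref{eq:var} give
\begin{equation}\label{eq:PZ}
\theta_T(A)\ge\frac{h(A)}{h(A)+\alpha(T)},\qquad\theta_T\ge\frac1{2\alpha(T)}.
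\end{equation}
A \emph{class} is an increasing, translation-invariant family of non-empty finite sets. Let $H(T)$ be the least $H\ge1$ such that $\alpha(T)\theta_T\le H$ and the Harnack inequality
\begin{equation}\label{eq:harnack}
\Pp(\xi_t^A\in\Cl\text{ for some }t\le2T)\ge H^{-1}\theta_T(A)\bigl(1\wedge\alpha(T)\Pp(\xi_T\in\Cl)\bigr)^{3/2}
\end{equation}
holds for all $A$ and all classes $\Cl$. Trivially, $H(T)\le\alpha(T)$. Set $U(T)=P^TV_T(o)$, and let $\hat U(T)$ be the infimum of $U(T')$ over scales $T'\ge T$. Then $\hat U$ is non-decreasing and $1\le\hat U(T)\le CT^{d+1}$.

We fix a small $\kappa>0$ in Section~\ref{sec:improve}, and put $b=10^5/\kappa$. For $\Lambda\ge2$, the hypothesis $\Hyp(T,\Lambda)$ states that, for all scales $r\le T$,
\[
H(r)\le\Gamma_r,\qquad\frac{\alpha(r)}r\le\Gamma_r^\kappa\,\frac{\alpha(T)}T,\qquad\hat U(T)\le\Gamma_r^b\,\hat U(r),\qquad\text{where }\Gamma_r=\Lambda(T/r)^\kappa.
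\]
It implies $\Hyp(r,\Gamma_r)$. We use its consequences
\[
\frac rT\le\frac{\alpha(r)}{\alpha(T)}\le\Gamma_r\frac rT,\qquad\frac1{2\alpha(r)}\le\theta_r\le\frac{\Gamma_r}{\alpha(r)}
\]
without comment. In Sections~\ref{sec:cap} and~\ref{sec:improve}, the constants $C,c$ depend only on $\N$, and not on $\kappa$.

We call $A$ \emph{$T$-small} if $\theta_T(A)\le1/2$, or if $A$ is minimal under inclusion among the sets with $\theta_T(A)>1/2$.

\begin{lemma}\label{lem:tail}
In the setting of \eqref{eq:var}, let $m=\E g(\xi_t^{A,O})$ and $\alpha'=\alpha(T)f(o)$. For $x>0$ and $q\in\Z_+$,
\[
\Pp\bigl(g(\xi_t^{A,O})\ge m+x\bigr)\le C_q\frac{\alpha'm}{x^2}\Bigl(\frac{\alpha'(m+x)}{x^2}\Bigr)^q.
\]
\end{lemma}

\begin{lemma}\label{lem:two}
Assume $\Hyp(T,\Lambda)$ and let $f\in\F_T$.
\begin{enumerate}
\item[(i)] If $A$ is $T$-small, then $P^Tf(A)\le C\theta_T(A)\alpha(T)f(o)$.
\item[(ii)] For every $A$, $P^Tf(A)\ge\Lambda^{-C}\theta_T(A)\alpha(T)P^Tf(o)$. Also, $P^{2T}f(o)\ge\Lambda^{-C}P^Tf(o)$.
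\item[(iii)] $U(T)\le\Lambda^C\hat U(T)$. If $T\ge4$, then $\theta_{T/4}(A)\le\Lambda^C\theta_T(A)$ for every $A$.
\end{enumerate}
\end{lemma}

Applied to $V_t$ at a scale $t\le T$, part (ii) bounds survival by population:
\begin{equation}\label{eq:pop}
\theta_t(S)\le\frac{\Gamma_t^C}{\alpha(t)U(t)}\sum_{j\ge0}e^{-j/t}\tau_{t+j}(S).
\end{equation}
The next lemma is used together with \eqref{eq:pop}. Given events $\Ev_i\in\G_i$ for the process $\xi$, we call $y$ \emph{$(u,i)$-bad} if the backward process from $(y,u+i)$, recentered and reflected in space, satisfies $\Ev_i$.

\begin{lemma}\label{lem:bad}
Assume $\Hyp(T,\Lambda)$ with $T\ge4$. Let $t<I\le T$ be scales, and suppose that $\Pp(\Ev_i)\le\pi/\alpha(I)$ for $i\le I$. If $A$ is $T$-small, then
\[
\sum_{u=T/4}^{T/2}\sum_{i\ge0}e^{-i/t}\,\E\,\#\{(u,i)\text{-bad }y\in\xi^A_{u+i}\}
\le\Bigl(\frac{\Lambda T}t\Bigr)^{Cb}\bigl(\sqrt\pi+e^{-I/(2t)}\bigr)\theta_T(A)\,T\alpha(t)U(t).
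\]
\end{lemma}

\subsection{Ancestral lines and the spine}\label{sec:lines}

Give the bonds independent uniform labels, and order the initial set. The parent of $y\in\xi_{t+1}^{A,O}$ is the first vertex of $\xi_t^{A,O}$ with an open bond to $y$. We order $\xi_{t+1}^{A,O}$ by parents, and then by labels. The ancestral line of a vertex is thus the lexicographically first open path to it.

Let $g_t$ be capacities for which $g_t(\xi_t^{S,O})$ is a martingale from every initial set $S$ and every initial time. The weight of $x\in\xi_t^{A,O}$ is
\[
\mu_t(x)=g_t(\{y\in\xi_t^{A,O}:y\le x\})-g_t(\{y\in\xi_t^{A,O}:y<x\}).
\]
For $x\in\xi_u^{A,O}$, let $F_t^x$ be the set of its descendants at time $t$, and let $E_t^x$ be the process started from its predecessors $\{y\in\xi_u^{A,O}:y<x\}$. Then
\[
m_t^x:=\sum_{y\in F_t^x}\mu_t(y)=g_t(E_t^x\cup F_t^x)-g_t(E_t^x)
\]
is a martingale. We often use the following fact.
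\begin{quote}
$(\ast)$ Given $\G_u$ and the whole history of $E^x$, the process $F^x$ is a process started from $x$ with an obstacle. Moreover, $S\mapsto g_t(E_t^x\cup S)-g_t(E_t^x)$ is a capacity bounded by $g_t$.
\end{quote}
The \emph{spine measure} $\Q$ is a measure on pairs of a configuration and a path $X$. Up to time $t$, it gives weight $\mu_t(x)$, times the law of the configuration, to the ancestral line of $x$. These measures are consistent in $t$ and have total mass $g_0(A)$.

\subsection{Proof of lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:tail}]
Reveal the vertices of the successive layers one at a time. The resulting martingale has jumps at most $ef(o)$. If its current value is $y$, its remaining variance is at most $2\alpha'y$: use Efron--Stein for the current layer and \eqref{eq:var} afterwards. If $x\ge2(q+1)ef(o)$, a rise by $x$ contains $q+1$ successive rises by $x/(2q+2)$, and we apply Doob's inequality to each. Otherwise $\alpha'/x\ge c_q$, and Chebyshev's inequality suffices.
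\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
(i) For $m=P^Tf(A)$, we have $m^2\le\theta_T(A)(m^2+\alpha(T)f(o)m)$. This proves the claim when $\theta_T(A)\le1/2$. Adding one point increases $m$ by at most $ef(o)$.

(ii) Let $r\le T$ be a scale, and write $H=H(r)$, $\alpha=\alpha(r)$. We first show that
\begin{equation}\label{eq:base}
f(A)\ge cH^{-5/2}\theta_r(A)\,\alpha\,f(o)\bigl(P^rf(o)/f(o)\bigr)^{3/2}.
\end{equation}
Normalize $f(o)=1$, and put $Y=f(\xi_r)$ and $K=e^2Hf(A)/\theta_r(A)$. Apply \eqref{eq:harnack} to the class $\{f\ge x\}$, and Doob's inequality to the supermartingale $e^{-t/r}f(\xi_t^A)$. Since $\alpha\Pp(Y>0)\le H$, this gives $\alpha\Pp(Y\ge x)\le H(K/x)^{2/3}$. Also $\E Y^2\le2\alpha\E Y$, so
\[
\tfrac12\E Y\le\E[Y\wedge4\alpha]\le CHK^{2/3}\alpha^{-2/3}.
\]
This is \eqref{eq:base}.

Let $x_j=P^jf(o)$ and $\lambda_r=x_{2r}/x_r$. Apply \eqref{eq:base} to $P^rf$ and $A=\xi_{3r}$, and take expectations. As $\theta_{4r}\alpha(r)\ge1/8$, we get $\lambda_{2r}\ge cH(r)^{-5/2}\lambda_r^{1/2}$. Since $\lambda_1\ge\varrho$, iteration gives $\lambda_T\ge\Lambda^{-C}$. The other claim is \eqref{eq:base} for $P^Tf$.

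(iii) Let $T'\ge T$ be a scale. For $u\in T\Z\cap[T',2T')$, part (ii) and \eqref{eq:PZ} give
\[
P^uV_T(o)\ge\Lambda^{-C}\theta_u\alpha(T)U(T)\ge\Lambda^{-C}(T/T')U(T).
\]
The sum of the left sides is at most $CU(T')$, which proves the first claim. For the second, apply (ii) to $h$ at scale $T/4$ and use \eqref{eq:PZ}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:bad}]
Define $f\in\F_T$ by $f(S)=\sum_je^{-j/T}\E|A+\xi_j^S|$, where $+$ is the sum of sets. Let $F=P^{T/4}f$. By duality, $P^kf(o)=P^kV_T(A)$, and the expected number of $(u,i)$-bad vertices in $\xi_{u+i}^A$ is $\E[|A+\xi_{u+i}|;\Ev_i]$. The sum over $u$ is therefore at most $e\,\E[F(\xi_i);\Ev_i]$.

For $i\le I$, this is at most $C\sqrt\pi F(o)$ by Cauchy--Schwarz and \eqref{eq:var}. For $i>I$, it is at most $e^{1+i/T}F(o)$. So the double sum is at most $Ct(\sqrt\pi+e^{-I/(2t)})F(o)$. Parts (ii), (i) and (iii) of Lemma~\ref{lem:two} give in turn
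\[
F(o)\le\Lambda^CP^{2T}V_T(A)\le\Lambda^C\theta_T(A)\alpha(T)U(T)\le\Lambda^C\Gamma_t^b\,\theta_T(A)\alpha(T)U(t).
\]
Finally, $t\alpha(T)\le T\alpha(t)$.
\end{proof}

\section{Improved bounds on the Harnack constant}\label{sec:improve}

We call a scale $T$ \emph{regular} if, for all scales $r\le T$,
\[
\alpha(r)/r\le(T/r)^{\kappa^2}\alpha(T)/T,\qquad\hat U(T)\le(T/r)^{b\kappa}\hat U(r).
\]

\begin{proposition}\label{prp:harnack}
If $\kappa$ is small enough, there is $\Lambda_0$ such that $\Hyp(T,\Lambda_0)$ holds at every regular scale $T$.
\end{proposition}

\subsection{The bootstrap argument}

The proof rests on two lemmas. The first extracts from the definition of $\alpha(T)$ an efficient way to grow a large value from one vertex. The second shows that any surviving cluster can make many such attempts.

\begin{lemma}\label{lem:eff}
There is $C_1$ with the following property. Let $s<T$ be scales with $\alpha(T)>e$, and set
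\[
\bar\alpha=\frac{\alpha(T)}{8eT},\qquad Z=\frac{\alpha(s)}{\bar\alpha s}\log_2\frac{2T}s,\qquad Z_1=Z^{C_1}.
\]
If $Z_1s\le T$, then there is $f\in\F_T$ with $f(o)=1$ such that, with probability at least $1/(Z_1\alpha(T))$, both of the following hold:
\begin{enumerate}
\item[(a)] $\max_{j\le2r}f(\xi_j)\ge r\alpha(T)/(Z_1T)$ for every scale $r\in[Z_1s,T]$;
\item[(b)] $f(\xi_j)\ge\alpha(T)/Z_1$ for some $j\in[T/Z_1,2T]$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:pack}
There is $C_0$ such that the following holds for all small $\kappa$ and all $\Lambda\ge\Lambda_*(\kappa)$. Assume $\Hyp(T,\Lambda)$, and let $\beta\in\{1,\frac12,\frac14,\dots\}$. Let $N$ be the least scale at least $(\Lambda/\beta)^{C_0}$. Put $s=T/N^5$ if $T\ge N^6$, and $s=0$ otherwise. Let $\Cl$ be a class, let $\zeta\in[1,2T]$ be a stopping time for $\xi$, and suppose that
\[
v:=\Pp(\zeta\ge\beta T,\ \xi_\zeta\in\Cl)\ge\beta/\alpha(T),\qquad\E(\zeta-s)^+\le KTv,\qquad1\le K\le(\Lambda/\beta)^2.
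\]
Then, for every $A$,
\[
\Pp(\xi_t^A\in\Cl\text{ for some }t\le T+\max\zeta)\ge c\,\theta_T(A)/K.
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prp:harnack}]
We show that $\Hyp(T,\Lambda)$ implies $H(T)\le\Lambda^{1/2}$ when $\Lambda$ is large. This suffices. Indeed, for regular $T$, let $\Lambda=\max_{r\le T}H(r)(r/T)^\kappa$, attained at $r$. If $\Lambda$ were large, then $\Hyp(T,\Lambda)$ and hence $\Hyp(r,H(r))$ would hold, giving $H(r)\le H(r)^{1/2}$.

\emph{The bound on $\alpha(T)\theta_T$.} Take $\beta\in(1/(2\Lambda),1/\Lambda]$, and let $N,s$ be as in Lemma~\ref{lem:pack}. We may assume $\alpha(T)>e$. We apply Lemma~\ref{lem:eff} at the scale $s_0=1\vee(T/N^6)$. For small $\kappa$ and large $\Lambda$, the hypothesis gives $Z\le\Lambda^{2\kappa}$. If $Z_1s_0>T$, then $s_0=1$ and $\alpha(T)\le eZ_1$.

Otherwise, let $\Cl=\{f\ge\alpha(T)/Z_1\}$. Let $\zeta$ be the earliest of three times: the first $j\ge\beta T$ with $\xi_j\in\Cl$, the first time $2r$ at which (a) fails, and $2T$. Then $v\ge1/(Z_1\alpha(T))$. Doob's inequality gives $\Pp(\zeta>2r)\le e^2Z_1T/(r\alpha(T))$ for the scales $r$ in (a). Summing over these scales, we see that $K=Z^C$ is admissible. Lemma~\ref{lem:pack} with $A=\{o\}$ and Doob's inequality give $c\theta_T/K\le e^3Z_1/\alpha(T)$. In all cases,
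\begin{equation}\label{eq:improved}
\alpha(T)\theta_T\le\Lambda^{C\kappa}.
\end{equation}

\emph{The Harnack inequality.} Let $v=\Pp(\xi_T\in\Cl)>0$, and take the largest admissible $\beta\le1\wedge\alpha(T)v$. Let $\zeta$ be the minimum of $T$ and the extinction time. By \eqref{eq:improved} at the lower scales, $r\theta_r\le\Gamma_r^{C\kappa}T/\alpha(T)$. Hence
\[
\E(\zeta-s)^+=\sum_{s\le j<T}\theta_j\le C(\Lambda N^{6\kappa})^{C\kappa}(\log N)\frac T{\alpha(T)}\le(\Lambda/\beta)^{1/4}\frac{Tv}\beta.
\]
Lemma~\ref{lem:pack} bounds the left side of \eqref{eq:harnack} from below by $c\Lambda^{-1/4}\beta^{5/4}\theta_T(A)$. Thus $H(T)\le\Lambda^{1/2}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:eff}}

Since $a(T)>1$, we can choose $f,g,A,O$ and $t_0\le T$ in \eqref{eq:var} such that
\[
f(o)=1,\qquad M_0:=\E g(\xi_{t_0}^{A,O})>0,\qquad\Var g(\xi_{t_0}^{A,O})\ge4\bar\alpha TM_0.
\]
Use the capacities $g_t\le ef$ of Section~\ref{sec:proofmain}, and normalize $\Q$ to be a probability measure. All processes are stopped at $t_0$. By $(\ast)$ and \eqref{eq:var}, for $x\in\xi_u^{A,O}$ and scales $r\le T$,
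\begin{equation}\label{eq:m2}
\E[(m^x_{u+r})^2\mid\G_u]\le C\alpha(r)\mu_u(x).
\end{equation}

\emph{Step 1: a clock along the spine.} Reveal the bonds leaving $\xi_j^{A,O}$ one at a time, starting with those of the last vertex. Consider the increments of the Doob martingale of $g(\xi_{t_0}^{A,O})$ caused by the bonds leaving $y$. Let $v_j(y)$ be the $\G_j$-conditional expectation of the sum of their squares. Set
\[
\A_t=\sum_{j<t\wedge t_0}\frac{v_j(X_j)}{\mu_j(X_j)}.
\]

Let $m'$ be the conditional expectation of $m_{j+1}^x$ given $\G_j$ and the bonds leaving $F_j^x$. By submodularity, each of these bonds changes $m'$ at least as much as it changes the Doob martingale. Therefore
\[
\Var(m'\mid\G_j)\ge\sum_{y\in F_j^x}v_j(y).
\]
In particular, $v_j$ vanishes where $\mu_j$ does, so $\Q[\A_T]\ge4\bar\alpha T$. Moreover, $m'$ is an increasing submodular function of the set of open bonds leaving $F_j^x$, and it vanishes on the empty set. Hence $m'\le m_j^x/\varrho$.

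The variance bound and \eqref{eq:m2} give $\Q[\A_{u+r}-\A_u\mid\G_u,X_u]\le C\alpha(r)$. Applying this twice, and using \eqref{eq:m2} again,
\begin{equation}\label{eq:clock1}
\Q[(\A_{u+r}-\A_u)^2]\le C\alpha(r)^2,\qquad\Q\Bigl(\max_{j\le u+r}m_j^{X_u}\ge w\Bigr)\le\frac{C\alpha(r)}w.
\end{equation}
Next, let $\psi(m)=m^2$ for $m\le w/\varrho$, continued by its tangent line, so that $\psi(m)\le2wm/\varrho$. Until $m^x$ reaches $w$, the conditional mean increment of $\psi(m_j^x)$ is at least $\sum_{y\in F_j^x}v_j(y)$. By optional stopping, the $\Q$-mean of the increase of $\A$ from time $u$ until $m^{X_u}$ reaches $w$ is at most $2w/\varrho$. Thus
\begin{equation}\label{eq:clock2}
\Q\Bigl(\A_{u+r}-\A_u\ge z,\ \max_{j\le u+r}m_j^{X_u}<w\Bigr)\le Cw/z.
\end{equation}

\emph{Step 2: a good starting time.} Call $u\in s\Z\cap[0,T)$ \emph{fast} if $\A_{u+r}-\A_u\ge\bar\alpha r$ for all $r\in s\Z\cap[s,T]$. Scan $[0,T)$ from the left. At a time that is not fast, skip an interval on which this inequality fails. The skipped intervals have total length at most $2T$, so
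\[
\A_T\le2\bar\alpha T+\sum_{u\text{ fast}}(\A_{u+s}-\A_u).
\]
By \eqref{eq:clock1} and Cauchy--Schwarz, some deterministic $u$ is fast with $\Q$-probability at least $Z^{-C}$.

Note that $\alpha(t)\le Z\bar\alpha t$ for scales $t\ge s$. We discard the events controlled by \eqref{eq:clock1} and \eqref{eq:clock2}, and in particular the event that $\A_{u+s}-\A_u>Z^C\bar\alpha s$. This gives
\[
\vartheta=Z^{-C},\qquad s'=Z^Cs,\qquad\bar m=Z^C\alpha(T),
\]
with different constants $C$, and an event $\Ev$ with $\Q(\Ev)\ge Z^{-C}$ on which:
\begin{itemize}
\item $m^{X_u}$ reaches $w:=\vartheta\bar\alpha s$ by time $u+s$, and $m_{t_0}^{X_u}\le\bar m$;
\item $m^{X_{u+s}}$ reaches $\vartheta\bar\alpha r$ within $r$ steps, for every scale $r\in[s',T]$;
\item $m^{X_{u+s}}$ does not reach $\vartheta\bar\alpha T$ within $T/Z^C$ steps.
\end{itemize}

Say that a space-time vertex is \emph{on track} if the process started from it has two properties. First, for every scale $r\in[s',T]$, the value of $f$ reaches $\vartheta\bar\alpha r/e$ within $r$ steps. Second, $f\ge\vartheta\bar\alpha T/e$ at some step in $[T/Z^C,T]$. This is an increasing event. Since $m_j^y\le ef(F_j^y)$, on $\Ev$ the vertex $(X_{u+s},u+s)$ is on track even with the obstacle $O\cup E^{X_u}$.

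\emph{Step 3: passing to a single vertex.} Let $J$ be the first time at which $\xi^S$ contains a vertex that is on track, and put $F(S)=\E e^{-J/s}$. Then $F\in\F_s$.

For $x\in\xi_u^{A,O}$, let $Y_x$ be the sum of $\mu_{t_0}(y)$ over those $y\in F_{t_0}^x$ whose ancestral line satisfies $\Ev$. Let $Y_x'=\E[Y_x\mid\G_{u+s}]$. Then $\sum_x\E Y_x'=M_0\Q(\Ev)$. Moreover, $Y_x'=0$ unless $m^x$ has reached $w$ by time $u+s$, and the expected number of such $x$ is at most $M_0/w$. By Cauchy--Schwarz,
\[
\sum_x\E[Y_x'^2]\ge wM_0\Q(\Ev)^2.
\]

For an upper bound, condition on $\G_u$ and on the history of $E^x$, and use the obstacle $O\cup E^x$. For a set $S$ at time $u+s$, let $S'$ be the set at time $t_0$ reached from those vertices of $S$ that are on track with this obstacle. Define
\[
g'(S)=\E\bigl[\bar m\wedge\bigl(g(E_{t_0}^x\cup S')-g(E_{t_0}^x)\bigr)\bigr],
\]
where the expectation is conditional. This is a capacity, and $g'\le\bar mF$. By submodularity, $Y_x'\le\E[g'(F_{u+s}^x)\mid\G_{u+s}]$. Also $\sum_x\E g'(F_{u+s}^x)\le M_0$. So $(\ast)$ and \eqref{eq:var} at scale $s$ give
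\[
\sum_x\E[Y_x'^2]\le C\alpha(s)\bar mF(o)M_0.
\]
Comparing the two bounds, we get $F(o)\ge Z^{-C}/\alpha(T)$.

Finally, for the process started from $o$, Doob's inequality gives $\Pp(J\le j)\le Z^Ce^{j/T}/\alpha(T)$. So the times $J>Z^Cs$ contribute at most half of $F(o)$, for a large $C$. Hence $\Pp(J\le Z^Cs)\ge Z^{-C}/\alpha(T)$. On this event, (a) and (b) hold if $C_1$ is large. \qed

\subsection{Proof of Lemma~\ref{lem:pack}}

Passing to a subset, we may assume that $A$ is $T$-small. We launch attempts inside $\xi^A$ and apply the second moment method to the number $W$ of successes. Each success gives the required event, because $\Cl$ is increasing.

If $s=0$, then $KTv\ge1$. At each time $u<T$ with $\xi_u^A\ne\varnothing$, launch the given stopping rule from one vertex, with probability $1/(KTv)$. An attempt succeeds with probability $1/(KT)$ and has mean duration at most $1$. When a later attempt is launched, an earlier successful one has either already succeeded or is still running. This gives $\E W^2\le5\E W$, while $\E W\ge\theta_T(A)/K$.

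From now on $s>0$. Set
\[
\ell=T/N,\qquad I=T/N^3,\qquad t=T/N^4,\qquad\Omega=\Lambda N^{6\kappa}/\beta.
\]
We choose $C_0$ large and then $\kappa$ small, so that each factor $\Omega^C$ below is at most $N^{1/10}$. The launch times $u$ form one residue class modulo $4s$ in $[3T/8,T/2]$, chosen in Step~3.

\emph{Step 1: one attempt.} Let $\theta^*=\theta_{\beta T/4}(\cdot)$, so that $\theta^*(o)\le\Omega^C/\alpha(T)$. Let $\Cl'$ be the class of sets that contain a set $S$ admitting a stopping time $\zeta'\le\max\zeta$ with
\[
y:=\Pp(\zeta'\ge\beta T/2,\ \xi_{\zeta'}^S\in\Cl)\ge\frac v{4\theta_s},\qquad\E\zeta'\le4KTy.
\]
Condition the given rule on $\G_s$. The histories violating either inequality contribute at most $v/2$ to $v$. On every history, $y\le\theta^*(\xi_s)$. Thus
\[
v^2/4\le\Pp(\xi_s\in\Cl')\,\E[\theta^*(\xi_s)^2]\le2\alpha(s)\theta^*(o)^2\,\Pp(\xi_s\in\Cl'),
\]
so $\alpha(s)\Pp(\xi_s\in\Cl')\ge\Omega^{-C}$. By \eqref{eq:harnack} at scale $s$, any set $A'$ with $\theta_s(A')>1/2$ enters $\Cl'$ within $2s$ steps with probability at least $\Omega^{-C}$. We then run $\zeta'$ from $S$. This attempt succeeds with probability at least $\Omega^{-C}s/T$.

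We discard the attempt with a suitable independent probability. Its success probability then becomes exactly
\[
\rho=\frac s{LKT},\qquad L=\lceil\Omega^C\rceil,
\]
and the mean time spent running $\zeta'$ is at most $4KT\rho$.

\emph{Step 2: $L$ starting sets at each launch time.} Let $w=u-\ell$. By Lemma~\ref{lem:two}(iii), for some $\delta_0=\Omega^{-C}$,
\[
\Pp\bigl(\theta_{T/2}(\xi_w^A)\ge\delta_0\bigr)\ge\theta_T(A)-\delta_0\theta_{T/4}(A)\ge\theta_T(A)/2.
\]
On this event, choose $\varnothing=S_0\subset S_1\subset\dots\subset S_L\subset\xi_w^A$ with $|\theta_{T/2}(S_i)-i\delta_0/L|\le\theta_{T/2}$. Let $S_i'$ be the set reached from $S_i$ at time $u$, and let $D_i=S_i'\setminus S_{i-1}'$. If $\theta_s(D_i)>1/2$, let $A_i\subset D_i$ be a minimal subset with this property, selected by a fixed rule. In all other cases, put $A_i=\varnothing$.

By \eqref{eq:var}, $\theta_{T/2-\ell}(S_i')$ has conditional mean $\theta_{T/2}(S_i)$ and variance at most $\alpha(\ell)\theta_{T/4}\le\Omega^C/N$. Also $\theta_{T/2}\le\Omega^C/N$. So, with conditional probability at least $1/2$, we have $\theta_{T/2-\ell}(D_i)\ge\delta_0/(2L)$ for all $i$. This forces $\theta_s(D_i)>1/2$, since otherwise Lemma~\ref{lem:two}(i) would give $\theta_{T/2-\ell}(D_i)\le C\alpha(s)\theta_{T/4}\le\Omega^CN^{-5}$.

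We launch an attempt from each non-empty $A_i$. Then
\begin{equation}\label{eq:first}
\E W\ge cL\rho\,(T/s)\,\theta_T(A)=c\,\theta_T(A)/K.
\end{equation}

\emph{Step 3: simultaneous attempts.} Fix $i<j$. In this step, the clocks of $\xi^{A_i}$ and $\xi^{A_j}$ start at $u$, and $\langle\cdot\rangle$ denotes the expectation averaged over the launch times. Recall that $\Pp(A_i\ne\varnothing)\le\theta_{T/4}(A)\le\Lambda^C\theta_T(A)$.

Define bad vertices by $\Ev_k=\{\theta_\ell(\xi_k)>1/N\}$. Since $\alpha(I)\theta_\ell\le\Omega^CN^{-2}$, Lemma~\ref{lem:tail} shows that $\pi=C_qN^{-q/2}$ is admissible in Lemma~\ref{lem:bad}, for every $q$. Choose $q$ large in terms of $b$, and then $\Lambda_*$ large. Then, for some residue class of launch times,
\[
\Bigl\langle\sum_ke^{-k/t}\#\{(u,k)\text{-bad }y\in\xi_{u+k}^A\}\Bigr\rangle\le N^{-2}\theta_T(A)\alpha(t)U(t).
\]

Now condition on $\G_w$, on the cluster of $S_i$ up to time $u$, and on all bonds after time $u$. This determines $A_i$. Every vertex of $A_j$ is reached from time $w$ through unexplored bonds. By duality, $A_j$ meets a given set $S$ with conditional probability at most $\theta_\ell(S)$. Therefore a vertex of $\xi_k^{A_i}$ that is not bad belongs to $\xi_k^{A_j}$ with conditional probability at most $1/N$.

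By Lemma~\ref{lem:two}(i), $P^{2t}V_t(A_i)\le C\alpha(s)U(t)$. We insert these bounds into \eqref{eq:pop} and use $\alpha(s)/\alpha(t)\le\Omega^C/N$, to get
\[
\bigl\langle\theta_t(\xi_t^{A_i}\cap\xi_t^{A_j})\bigr\rangle\le\Omega^CN^{-2}\theta_T(A).
\]
If both processes survive for $2t$ steps, then either they survive for $t$ steps disjointly, or their intersection at step $t$ survives for $t$ more steps. We have $\theta_t(A_i)\le\Omega^C/N$ by Lemma~\ref{lem:two}(i), and likewise for $A_j$. So the BK inequality gives
\[
\bigl\langle\mathbf 1\{\xi_{2t}^{A_i}\ne\varnothing,\ \xi_{2t}^{A_j}\ne\varnothing\}\bigr\rangle\le\Omega^CN^{-2}\theta_T(A).
\]
Lemma~\ref{lem:two}(i) and \eqref{eq:var} also give $\langle\theta^*(\xi_{2t}^{A_i})^2\rangle\le\Omega^C(s/T)(t/T)\theta_T(A)$.

A successful attempt survives for $\beta T/2$ steps. By Cauchy--Schwarz, the averaged probability that both attempts succeed is at most $\Omega^CN^{-1/2}(s/T)\theta_T(A)$. Summing over $i,j$ and the launch times, simultaneous pairs contribute at most $\theta_T(A)/K$ to $\E W^2$.

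\emph{Step 4: attempts at different times.} Given the past, each later attempt succeeds with probability at most $\rho$. At its launch, an earlier successful attempt has either already succeeded or is still running $\zeta'$. A run of length $\zeta'$ covers at most $\zeta'/(2s)$ later launch times. So the expected number of successful pairs that begin with a given attempt is at most
\[
L\rho\,(\rho T/s+2KT\rho/s)\le3\rho.
\]
Hence $\E W^2\le7\E W+\theta_T(A)/K$. Together with \eqref{eq:first}, this proves the lemma. \qed

\section{Bounds on the displacement}\label{sec:disp}

From now on $\kappa$ is fixed, and constants may depend on it. Let $\Bx(L)=[-L,L]^d$. Diameters are taken in the supremum norm. Let $R(T)$ be the least integer $R\ge1$ such that
\[
\Pp(\xi\text{ leaves }\Bx(kR)\text{ by time }T)\le e^{-k}/\alpha(T)\qquad\text{for all integers }k\ge1.
\]
Then $R(T)\le CT$. Define, with the maximum over scales,
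\[
R_*(T)=\max_{r\le T}R(r)\,r^{-0.55}.
\]

The first lemma shows that $R(T)$ is not determined by rare events. The second gives a modulus of continuity for all open paths.

\begin{lemma}\label{lem:jump}
If $\Hyp(T,\Lambda)$ holds and $R(T)\ge C$, then
\[
\Pp\bigl(\xi\text{ leaves }\Bx(R(T)/20)\text{ by time }CT\log\Lambda\bigr)\ge\Lambda^{-C}/\alpha(T).
\]
\end{lemma}

\begin{lemma}\label{lem:holder}
Let $T$ be regular, and let $r_0\le T$ and $r\le cr_0^2/T$ be scales. Outside an event of probability at most $C(r/T)^2/\alpha(T)$, the following holds. On every time interval of length $r$, every open path from $(o,0)$ of length at most $T/2$ has diameter at most
\[
CR_*(r_0)\,T^{0.55}(r/T)^{0.53}.
\]
\end{lemma}

\subsection{An a priori bound}

\begin{corollary}\label{cor:apriori}
If $T$ is regular and $r_0\le T'\le cT$ are scales, then $R_*(T')\le C(T/r_0)^2R_*(r_0)$.
\end{corollary}

\begin{proof}
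It suffices to bound $R(T')T'^{-0.55}$ for every such $T'$, and we may assume $R(T')\ge C$. Take the largest scale $r\le c'r_0^2/T$, where $c'$ is small. If there is none, the bound $R(T')\le CT$ suffices. By Lemma~\ref{lem:jump} with $\Lambda=\Lambda_0(T/T')^\kappa$, the process leaves $\Bx(R(T')/20)$ by time $T/2$ with probability at least $c(r_0/T)/\alpha(T)$. This exceeds the exceptional probability in Lemma~\ref{lem:holder}. Hence $R(T')\le C(T/r)^{0.47}R_*(r_0)T^{0.55}$, which gives the claim.
\end{proof}

\subsection{Proof of lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:jump}]
Let $L=\lfloor R(T)/5\rfloor$, which exceeds the range of $\N$. Let $J$ be the first time at which an open path from $S\times\{0\}$ has diameter at least $L$. Then $f(S)=\E e^{-J/T}$ belongs to $\F_T$. Suppose that the conclusion fails. As $\theta_T\le\Lambda/\alpha(T)$, we then have $f(o)\le\delta_1/\alpha(T)$, where $\delta_1=\Lambda^{-C}$ and the exponent can be made as large as we need.

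Let $\pi_k$ be the probability of leaving $\Bx(kL)$ by time $T$, so that $\pi_1\le ef(o)$. We claim that $\pi_{k+2}\le\pi_k/4$ for $k\ge1$. This gives $R(T)\le4L$, a contradiction.

Let $g_u(S)$ be the probability that the process started at time $u$ from $S\cap\Bx((k+1)L)$ leaves $\Bx((k+2)L)$ by time $T$. Then $g_u\le ef$. Let $O$ be the complement of $\Bx((k+1)L)$ at all times. The process $Y_u=g_u(\xi_u^{\{o\},O})\in[0,1]$ is a supermartingale with $Y_0=\pi_{k+2}\le1/16$.

For scales $r\le T$, we have $\alpha(r)f(o)\le\Lambda\delta_1(r/T)^{3/4}$. So Lemma~\ref{lem:tail} with $q=1$ gives
\[
\Pp\bigl(Y_{u+r}-Y_u\ge c(r/T)^{1/16}\bigr)\le C\Lambda^2\delta_1^2(r/T)^{5/4}\pi_{k+2}.
\]
Sum this over all dyadic intervals in $[0,T]$. For small $c$, we get $\Pp(\max_uY_u\ge1/8)\le\pi_{k+2}/2$. Stopping at the exit time from $\Bx(kL)$ now gives $\pi_{k+2}\le\pi_k/8+\pi_{k+2}/2$, as claimed.
\end{proof}

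\begin{proof}[Proof of Lemma~\ref{lem:holder}]
Put $N=T/r$ and $k=\lceil N^{0.01}\rceil$, and take a scale $I\in[rN^{0.01},2rN^{0.01})$. Then $4r\le I\le r_0$, and
\[
L:=kR(I)\le CR_*(r_0)T^{0.55}N^{-0.53}.
\]
We first consider intervals $[u_0,u_0+r]$ after which the path continues for at least $2r$ steps, and bound the probability that the diameter there exceeds $2L$. The intervals with $u_0<I/2$ contribute at most $e^{-k}/\alpha(I)$.

For the others, let $\Ev_i$ be the event that $\xi$ leaves $\Bx(L)$ by time $i$. Then $\pi=e^{-k}$ is admissible in Lemma~\ref{lem:bad}. Let $S_u\subset\xi_{u+2r}$ be the set of endpoints of open paths from the origin whose part in $[u,u+2r]$ has diameter larger than $2L$. Every vertex reached from $S_u$ at a time $u+i$ is $(u,i)$-bad.

An interval as above makes $S_u$ survive for $r$ steps, for each $u\in[u_0-r,u_0]$. So its probability is at most $r^{-1}\sum_{u=I/4}^{T/2}\E\theta_r(S_u)$. We use \eqref{eq:pop} with $t=r$, and Lemma~\ref{lem:bad} at each scale in $[I,T]$. The total probability is at most
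\[
CN^C\exp(-cN^{0.01})/\alpha(T)\le CN^{-2}/\alpha(T).
\]

Finally, apply this bound at all scales $r'\le r$. An arbitrary interval $[v-r,v]$ is covered by its last two steps and the intervals $[v-4r',v-2r']$ with $r'\le r/4$. Both the probabilities and the diameters sum geometrically.
\end{proof}

\section{Diffusive bounds on the spine}\label{sec:spine}

In this section, $g_t=h$ and there is no obstacle. Let $\Q_{A,u}$ be the spine measure started from an ordered set $A$ at time $u$. Its mass is $h(A)$. The probability measure $\Q_o=\Q_{\{o\},0}$ is invariant under $x\mapsto-x$.

For $u\le u'$, we define a measure $\nu_{u,u'}$. Run $\xi$ up to time $u$. For each $x\in\xi_u$, continue its ancestral line according to $\Q_{\{x\},u}$, and sum over $x$. Then restrict to the event that $X[0,u']$ is an ancestral line of $\xi$. Starting the spine earlier adds predecessors, which lowers the weights by submodularity. Hence
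\begin{equation}\label{eq:mono}
\nu_{w,w'}\le\nu_{u,u'}\qquad\text{whenever }[u,u']\subset[w,w'].
\end{equation}
The mass $|\nu_{u,u}|$ equals $\tau_u$, and $\nu_{0,u'}=\Q_o$. For a fixed scale $n$, it follows that
\[
\D(r)=\sum_{u\ge0}e^{-u/n}|\nu_{u,u+r}|
\]
is non-increasing, with $n\le\D(r)\le G(n)$. Also $\D(0)\le C\D(1)$: with probability at least $c$, a vertex has exactly one open outgoing bond and no other open bond enters its endpoint.

We call a scale $T$ \emph{good} if it is regular and $\D(r)\le(T/r)^\kappa\D(T)$ for all scales $r\le T$.

\begin{proposition}\label{prp:record}
For every $j_0$, there is a scale $M$, independent of $n$, such that no scale $T\in[M^2,n/M^2]$ has all of the following properties.
\begin{enumerate}
\item[(i)] For $j_0\le j\le\log_2M$, both $[2^jT,4^jT]$ and $[4^{-j}T,2^{-j}T]$ contain a good scale.
\item[(ii)] $\D(T/M)\le(1+1/M)\D(MT)$.
\item[(iii)] $R(T)=R_*(T)\,T^{0.55}$.
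\end{enumerate}
\end{proposition}

Suppose that $T$ has these properties. We write $r\ll r'$ if $r'/r$ exceeds a large constant, which may depend on $j_0$ and on earlier choices. We choose a bounded number of scales. By (i), each can be taken good and within a bounded ratio of $T$. The number $M$ is chosen last, so that they all lie in $[T/M,MT]$.

\subsection{Mixing and regeneration}

For $\Ev\in\G_v$ and a scale $v$, Cauchy--Schwarz gives
\begin{equation}\label{eq:CS}
\Q_{A,u}(\Ev)^2\le h(A)\bigl(h(A)+\alpha(v)\bigr)\Pp(\Ev).
\end{equation}

Let $w<v$ be scales, where $v$ or $8v$ is regular. Suppose that the process starts from $A$ at a time $u\le w$, and that $h(A)\le\alpha(r)$ for some scale $r\le w$. Let $\mathcal M$ be the event that two vertex-disjoint open paths lead from the process at time $w$ to time $v$. By the BK inequality and Lemma~\ref{lem:two}(ii),
\[
\Pp(\mathcal M)\le Ch(A)\bigl(h(A)+\alpha(w)\bigr)/\alpha(v)^2.
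\]
Therefore
\begin{equation}\label{eq:merge}
\Q_{A,u}(\mathcal M)\le Ch(A)(w/v)^{1/4}.
\end{equation}
Outside $\mathcal M$, Menger's theorem gives a vertex after time $w$ through which all surviving paths pass. In that case, any subset chosen by time $w$ that survives to time $v$ produces the same \emph{ordered} set at time $v$ as the whole process.

\begin{lemma}\label{lem:mix}
Let $T_2\ge T$ be good, let $t\le T$ be a scale, and let $\eta>0$. There is a good scale $r_1\le t$, with $T/r_1$ bounded in terms of $j_0,\eta,T_2/T,T/t$, for which the following holds. Let $\Phi$, with $|\Phi|\le1$, be a function of at most two increments of $X$ within $[t,T_2/4]$, with Lipschitz constant $T/(tR(T))$ in each. Then
\[
\bigl|\Q_{A,u}[\Phi]-h(A)\Q_o[\Phi]\bigr|\le\eta\,h(A)\qquad\text{whenever }u\le r_1\text{ and }h(A)\le\alpha(r_1).
\]
\end{lemma}

\begin{lemma}\label{lem:regen}
Let $r_0$ be good, let $K\le r_0$ be a large scale, and put $s=r_0/K$. In the process started from $(X_u,u)$, consider the predecessors and the descendants of $X_{u+s}$. Let $\mathcal B$ be the event that the predecessors survive to time $u+r_0$, or that the set $F$ of descendants at that time has $h(F)\ge K^{1/8}\alpha(r_0)$. Then
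\[
\sum_{u\ge0}e^{-u/n}\nu_{u,u+s}(\mathcal B)\le CK^{-1/16}\D(r_0).
\]
\end{lemma}

\subsection{Proof of Proposition~\ref{prp:record}}

Let $L=R(T)/20$. We show that the spine stays well inside $\Bx(L)$, and then that it does not.

\emph{Step 1: confinement.} We claim that, for any good $T_2\ge T$ within a bounded ratio of $T$ and any fixed $\eta_0>0$,
\begin{equation}\label{eq:conf}
\Q_o\bigl(\operatorname{diam}X[0,T_2/4]>L/4\bigr)\le\eta_0,
\end{equation}
provided that $M$ is large. Take $t\ll T$, and put $k=T_2/t$. By Lemma~\ref{lem:holder} and \eqref{eq:CS}, outside an event of $\Q_o$-probability $C/k$, the spine has diameter at most
\[
L_t=CR_*(T)\,T_2^{0.55}k^{-0.53}
\]
on every interval of length $t$ in $[0,T_2/4]$. Fix one coordinate. For $1\le i<k/4$, let $\Phi_i$ be that coordinate of $(X_{(i+1)t}-X_{it})/L_t$, truncated to $[-1,1]$. By symmetry, $\Q_o[\Phi_i]=0$.

Let $\eta\ll1/k$, and take $r_1$ from Lemma~\ref{lem:mix}. In Lemma~\ref{lem:regen}, choose $K$ large, and then a good $r_0\ll r_1$ with $K^{1/8}\alpha(r_0)\le\alpha(r_1)$. Viewing each path from time $u$, define
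\[
\mathbf P=\frac1{\D(T_2)}\sum_ue^{-u/n}\nu_{u,u+T_2},\qquad
\mathbf P_w=\frac1{\D(T_2)}\sum_ue^{-u/n}\nu_{u+w,u+w+s}\quad(0\le w\le T_2/2).
\]
Here $\mathbf P$ is a probability measure, and $\mathbf P\le\mathbf P_w$ by \eqref{eq:mono}. By (ii), the mass of $\mathbf P_w$ is at most $e^{T_2/n}(1+1/M)\le1+\eta$.

Under $\mathbf P_w$, condition on the configuration up to time $w+r_0$ and on the path up to time $w+s$. Outside $\mathcal B$, the path after time $w+r_0$ follows the spine measure started from $F$, and Lemma~\ref{lem:mix} applies to it.

Let $j\ge i+2$. Taking $w=(i+1)t$ gives $|\mathbf P[\Phi_i\Phi_j]|\le C\eta$. Taking $w=0$ gives $|\mathbf P[\Phi_i\Phi_j]-\Q_o[\Phi_i\Phi_j]|\le C\eta$. Thus $|\Q_o[\Phi_i\Phi_j]|\le1/k$, and any sum of $m$ consecutive $\Phi_i$ has second moment at most $4m$. By dyadic decomposition, the largest partial sum has second moment at most $Ck\log^2k$. By (iii),
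\[
L_t\sqrt k\log k=CR(T)(T_2/T)^{0.55}k^{-0.03}\log k.
\]
This is an arbitrarily small multiple of $L$ when $k$ is large, which proves \eqref{eq:conf}.

\emph{Step 2: escape.} Constants in this step may depend on $j_0$. By (i), $\Hyp(T,\Lambda)$ holds for a bounded $\Lambda$, and by (iii), $R(T)\ge T^{0.55}$. By Lemma~\ref{lem:jump}, there is a good $T_1\gg T$ such that $\xi$ leaves $\Bx(L)$ by time $T_1/4$ with probability at least $c/\alpha(T)$.

Choose a good $r\ll T$. By Lemma~\ref{lem:holder} at scale $T_1$, outside an event of probability $C(r/T_1)^2/\alpha(T)$, no open path from the origin moves more than $L/8$ in $3r$ steps before time $T_1/2$. Hence, for some multiple $u\le T_1/4$ of $r$,
\begin{equation}\label{eq:far}
\E\,\theta_r\bigl(\xi_u\setminus\Bx(7L/8)\bigr)\ge c(r/T_1)/\alpha(T).
\end{equation}

Now choose a good $T_2\gg T_1$, and put $v=T_2/8$. Let $\Cl$ be the class of sets containing an ordered set $S$ with
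\[
h(S)\ge c\alpha(r),\qquad\Q_{S,0}\bigl(\operatorname{diam}X[0,v]\le L/4\bigr)\ge h(S)/2.
\]
We have $\Q_o(h(\xi_r)<c\alpha(r))\le c\alpha(r)\theta_r\le1/10$ for small $c$. Together with \eqref{eq:conf}, this gives $\Q_o(\xi_r\in\Cl)\ge1/2$. By \eqref{eq:CS}, $\alpha(r)\Pp(\xi_r\in\Cl)\ge1/8$.

Apply \eqref{eq:harnack} to the set in \eqref{eq:far}, and use the modulus of continuity again. With probability at least $c(r/T_1)/\alpha(T)$, the process $\xi$ contains such a set $S$, lying outside $\Bx(3L/4)$, at a stopping time at most $T_1$. The spine from $S$ is outside $\Bx(L/2)$ at time $v$ with weight at least $h(S)/2$. By \eqref{eq:merge} with $w=T_1$, and the remark after it,
\[
\Q_o\bigl(X_v\notin\Bx(L/2)\bigr)\ge c(r/T_1)^2-C(T_1/v)^{1/4}.
\]
The constants do not depend on $T_2$. We choose $T_2$ so that the right side is at least $c(r/T_1)^2/2$. This contradicts \eqref{eq:conf} for small $\eta_0$. \qed

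\subsection{Proof of lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:mix}]
Take good scales $r_1\ll r_2\ll\dots\ll r_J\ll t$, and a small $\eta'>0$. Let $M_j$ and $m_j$ be the supremum and the infimum of $\Q_{A,u}[\Phi]/h(A)$ over $u\le r_j$ and non-empty ordered sets $A$ with $h(A)\le\alpha(r_j)$. It suffices to show that
\begin{equation}\label{eq:osc}
M_j-m_j\le(1-c)(M_{j+1}-m_{j+1})+C\eta',
\end{equation}
with $c,C$ independent of $J$ and $\eta'$. We can then take $J$ large and $\eta'$ small.

Write $r=r_j$, $m=m_{j+1}$ and $\Delta=M_{j+1}-m_{j+1}$. For $u\le3r$, the ratio $\Q_{\xi_r,u}[\Phi]/h(\xi_r)$ is the $\Q_o$-conditional expectation of $\Phi$ for the path shifted by $r-u$ in time. By Lemma~\ref{lem:holder}, \eqref{eq:CS} and (iii), with $\Q_o$-probability at least $7/8$ these ratios differ from each other by at most $\eta'$. Also, $h(\xi_r)\ge c\alpha(r)$ with $\Q_o$-probability at least $7/8$.

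Replacing $\Phi$ by $-\Phi$ if necessary, we find that, with $\Q_o$-probability at least $3/8$, the ordered set $S=\xi_r$ satisfies
\[
h(S)\ge c\alpha(r),\qquad\Q_{S,u}[\Phi]\ge(m+\Delta/2-\eta')h(S)\quad\text{for all }u\le3r.
\]
By \eqref{eq:CS}, the class $\Cl$ of sets containing such an $S$ has $\alpha(r)\Pp(\xi_r\in\Cl)\ge c$.

Now start from $A$ at a time $u\le r$, where $h(A)\le\alpha(r)$. By \eqref{eq:harnack} and \eqref{eq:PZ}, the process contains such an $S$ at a stopping time at most $3r$, with probability at least $ch(A)/\alpha(r)$.

Take a good $v$ with $r\ll v\ll r_{j+1}$, and let $Z$ be the ordered set at time $v$. Then
\[
\Q_{A,u}[\Phi]-mh(A)=\E\bigl[\Q_{Z,v}[\Phi]-mh(Z)\bigr].
\]
By \eqref{eq:var} and \eqref{eq:merge} with $w=4r$, the event $\{h(Z)>\alpha(r_{j+1})\}\cup\mathcal M$ has $\Q_{A,u}$-measure at most $\eta'h(A)$. Outside this event, the integrand is non-negative, and it equals the corresponding quantity for the process from $S$ if that process survives. It follows that
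\[
m_j\ge m_{j+1}+c\Delta-C\eta',\qquad M_j\le M_{j+1}+C\eta',
\]
which is \eqref{eq:osc}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:regen}]
Let $K_j=K^{2^j}$, $r_{j+1}=r_j/K_j$ and $m_j=K_j^{1/8}\alpha(r_j)$. We stop at the first $r_{j+1}<1$, which we replace by $0$. Define $\mathcal B_j$ as $\mathcal B$, with $r_{j+1},r_j,m_j$ in place of $s,r_0,K^{1/8}\alpha(r_0)$. Let
\[
e_j=\sum_ue^{-u/n}\nu_{u,u+r_{j+1}}(\mathcal B_j).
\]

Under $\nu_{u,u+r_{j+1}}$, condition on the configuration up to time $u+r_{j+1}$ and on $z=X_{u+r_{j+1}}$. Let $S$ be the set of predecessors of $z$ in the process started from $(X_u,u)$. The total weight of the future is $h(S\cup\{z\})-h(S)$.

Given the future cluster of $S$, the expected weight of the descendants of $z$ is a decreasing function of that cluster, by $(\ast)$ and submodularity. By the Harris inequality, the event that $S$ survives to time $u+r_j$ therefore has relative weight at most $\theta_{r_j/2}(S)$. If $h(S)<m_{j+1}$, Lemma~\ref{lem:two}(ii) bounds this by $CK_j^{C\kappa-3/4}$.

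If $S$ dies out, the weight of the descendants is $h(F)$. By $(\ast)$ and \eqref{eq:var}, the event $\{h(F)\ge m_j\}$ then has relative weight at most $C\alpha(r_j)/m_j=CK_j^{-1/8}$.

Finally, $h(S)\ge m_{j+1}$ implies $\mathcal B_{j+1}$. Indeed, outside $\mathcal B_{j+1}$, the set $S$ consists of descendants of $X_{u+r_{j+2}}$. At the last step, $S$ is empty. Since $r_0$ is good, $\D(r_{j+1})\le CK_j^{2\kappa}\D(r_0)$. Using \eqref{eq:mono} and the smallness of $\kappa$, we obtain
\[
e_j\le e_{j+1}+CK_j^{-1/16}\D(r_0),
\]
where the term $e_{j+1}$ is absent at the last step. Summing over $j$ proves the lemma.
\end{proof}

\section{Completing the argument}\label{sec:complete}

\begin{proof}[Proof of Proposition~\ref{prp:dich}]
Suppose that $n=2^N$ is large, $\alpha(n)>n^{1-\varepsilon}$ and $G(n)<n^{1+\varepsilon}$. We identify the scale $2^k$ with its index $k\in[0,N]$.

\emph{Most scales are good.} The sequences
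\[
\log_2\bigl(2^k/\alpha(2^k)\bigr),\qquad\log_2\hat U(2^k),\qquad-\log_2\D(2^k)
\]
are non-decreasing. Their total increases are at most $\varepsilon N+2$, $5N$ and $\varepsilon N$, respectively. For a non-decreasing sequence $x_k$ with total increase $x$, at most $x/\sigma$ indices $k$ admit some $j<k$ with $x_k-x_j>\sigma(k-j)$; this follows by scanning from the right. Since $b\kappa=10^5$, at most $10^{-4}N$ scales fail to be good when $\varepsilon$ is small.

\emph{An upper bound on $R$.} Fix a large $j_0$, and take $M$ from Proposition~\ref{prp:record}. Let $Y\subset[0,N]$ be the union of two families of integer intervals:
\begin{itemize}
\item the intervals with at least $j_0$ points, at least half of which are not good;
\item the $j_0$-neighborhoods of the indices that violate (ii), or that lie within $2\log_2M$ of $0$ or $N$.
\end{itemize}
The first family covers at most $4\cdot10^{-4}N$ indices. The second covers at most $C(j_0,M)(\varepsilon N+1)$ indices. We now fix $\varepsilon\le10^{-3}$ so small that $|Y|\le10^{-3}N$ for large $N$.

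Every $k\notin Y$ satisfies (i) and (ii). By Proposition~\ref{prp:record}, it violates (iii), which means that $R_*(2^k)=R_*(2^{k-1})$.

Let $[k_1,k_2]$ be a component of $Y$ with $k_1>0$ and $k_2<N$. It has at least $j_0$ points. By (i) at $k_2+1$, there is a good index in $[k_2+1+j_0,k_2+1+2j_0]$. If $j_0$ is large, Corollary~\ref{cor:apriori} gives
\[
R_*(2^{k_2})\le C\,4^{k_2-k_1+2+2j_0}R_*(2^{k_1-1})\le2^{8(k_2-k_1+1)}R_*(2^{k_1-1}).
\]
On the component containing $0$, we use $R(T)\le CT$. Thus $R_*(2^k)\le C2^{8|Y|}$ for every $k\notin Y$. Choosing a good $k\notin Y$ with $k\ge0.99N$, we obtain a regular scale $T\ge n^{0.99}$ with
\begin{equation}\label{eq:upperR}
R(T)\le Cn^{0.558}.
\end{equation}

\emph{A lower bound on $R$.} By Proposition~\ref{prp:harnack}, $\theta_{T/2}\le C/\alpha(T)\le Cn^\varepsilon/T$. If $x\in\xi_T$, then the forward process from $(o,0)$ and the backward process from $(x,T)$ both survive for $T/2$ steps. These events are independent, so $\Pp(x\in\xi_T)\le\theta_{T/2}^2$. By the definition of $R(T)$, the vertices outside $\Bx(CR(T)\log n)$ contribute at most $1/2$ to $\tau_T$. Since $\tau_T\ge1$,
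\[
\tfrac12\le\bigl(CR(T)\log n\bigr)^d\,n^{2\varepsilon-1.98}.
\]
For $d\le3$ and large $n$, this gives $R(T)\ge n^{0.65}$, which contradicts \eqref{eq:upperR}. This completes the proof of Proposition~\ref{prp:dich}, and hence of Theorem~\ref{thm:main}.
\end{proof}

\end{document}
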